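\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\e}{\epsilon}
\newcommand{\D}{\Delta}
\DeclareMathOperator{\covol}{covol}

\title{The large sieve for newforms on $GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using the mirabolic restriction of essential Whittaker functions, we determine the exponent of the large sieve for the Fourier coefficients of newforms on $GL(n)$ in the conductor aspect, for sums of any length. We also obtain the optimal large sieve for classical newforms with trivial character and varying level.

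\medskip
\noindent Mathematics Subject Classification: 11F30, 11F70, 11N35.
\end{abstract}

\section*{Introduction}

Let $\A$ be the ring of adeles of $\Q$, and write $G_n$ for $GL(n)$. We fix $T>0$. By a \emph{newform} on $G_n$, we mean a cuspidal automorphic representation $\pi$ of $G_n(\A)$, with central character trivial on $\R_{>0}$, such that $\pi_\infty$ has a nonzero $O(n)$-fixed vector and a Langlands parameter $\mu_\pi\in\C^n$ of norm at most $T$. We denote its conductor by $q_\pi$. For an integer $q\geq 1$, we consider three families:
\begin{itemize}
\item $\F_0(q)$, the newforms of conductor $q$ with trivial central character;
\item $\F_1(q)$, all newforms of conductor $q$;
\item $\F_2(q)$, all newforms of conductor at most $q$.
\end{itemize}
The family $\F_\kappa(q)$ has about $q^{n-1+\kappa}$ elements.

For a prime $p$, let $\alpha_\pi(p)$ be the list of inverse roots of $L(s,\pi_p)$, completed by zeros to have length $n$. For a tuple $\m=(m_1,\dots,m_n)$ of positive integers, we set
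$$w(\m)=m_1m_2^2\cdots m_n^n,\qquad A_\pi(\m)=\prod_p s_{\lambda(p)}(\alpha_\pi(p)),$$
where $s_{\lambda(p)}$ is the Schur polynomial of the partition $\lambda(p)_i=v_p(m_i\cdots m_n)$. These numbers are the Fourier coefficients of $\pi$, and $\lambda_\pi(m)=A_\pi(m,1,\dots,1)$ is the $m$-th coefficient of $L(s,\pi)$.

For a finite family $\F$, let $\D(\F,X)$ be the smallest constant such that
$$\sum_{\pi\in\F}\Big|\sum_{w(\m)\leq X}a(\m)A_\pi(\m)\Big|^2\leq \D(\F,X)\sum_{w(\m)\leq X}|a(\m)|^2$$
for all complex $a(\m)$. We define $\D^\circ$ in the same way using only the $\m$ with $m_n=1$, and $\D^L$ using only the $\m=(m,1,\dots,1)$. Thus $\D^L\leq\D^\circ\leq\D$. The large sieve problem is to find the size of these constants. Perfect orthogonality would give $|\F|+X$.

We set
$$D_\kappa(q,X)=\sum_{i=0}^n q^{n-1+\kappa}\Big(\frac{X}{q^{i-1+\kappa}}\Big)^{i/n}.$$
The first term is $q^{n-1+\kappa}$ and the last one is $X$. Let $D_0^\circ$ be $D_0$ without its term $i=1$, and let $D_\kappa^\circ=D_\kappa$ for $\kappa=1,2$. Implied constants may depend on $n$, $T$, $\e$, and on the exponent $\nu$ below.

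\begin{mthm}\label{A}
For $n\geq2$, $\kappa\in\{0,1,2\}$, and all $q,X\geq1$, one has
$$\D(\F_\kappa(q),X)\ll (qX)^\e D_\kappa(q,X),\qquad \D^\circ(\F_\kappa(q),X)\ll (qX)^\e D^\circ_\kappa(q,X).$$
\end{mthm}

The intermediate terms cannot be removed.

\begin{mthm}\label{B}
Let $n\geq3$, $\kappa\in\{0,1,2\}$ and $\nu\geq0$. As $q$ tends to infinity through the primes,
$$\D(\F_\kappa(q),q^\nu)=q^{o(1)}D_\kappa(q,q^\nu).$$
If $\nu\leq4$, one also has $\D^L(\F_\kappa(q),q^\nu)=q^{o(1)}D^\circ_\kappa(q,q^\nu)$.
\end{mthm}

So for $n\geq3$, the coefficients of $L(s,\pi)$ satisfy the bound $|\F|+X$, up to $q^\e$, as far as $X=q$ for the first two families and $X=q^2$ for the third. That bound fails immediately beyond these exponents.

For $n=2$, we can also vary the level and keep the character trivial. This case of the problem is discussed in \cite[Chapter 7]{IK} and in \cite{Y}.

\begin{mthm}\label{C}
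Let $\F$ be the family of newforms on $G_2$ with trivial central character and conductor at most $q$, or the analogous family of holomorphic newforms of a fixed weight. Then $\D^L(\F,X)\ll(qX)^\e(q^2+X)$. In the second case the constant may depend on the weight.
\end{mthm}

Here are the closest results that we know. For $n=2$, the bound $q+X$ for $\F_0(q)$ is due to Deshouillers and Iwaniec (\cite{DI}). Iwaniec and Li (\cite{IL}) discovered the extra term $q^{3/2}X^{1/2}$ for holomorphic forms on $\Gamma_1(q)$. Young (\cite{Y}) proved the analogue of Theorem \ref{C} for Eisenstein series, and we deduce Theorem \ref{C} from his result.

For general $n$, sharp bounds were known for short sums and for long sums. Venkatesh (\cite{V}) treated $X$ up to a small power of $q$. Blomer (\cite{Bl}) proved $\D^L(\F_0(q),X)\ll q^{n-1+\e}$ for $q$ prime and $X\ll q$. At the other end, the method of Duke and Kowalski (\cite{DK}), developed further in \cite{TZ} and \cite{PT}, leads to bounds of the shape $X+q^n|\F|$. For $\F_2(q)$ at the critical length $X=q^{n+1}$ this is $q^{2n+1}$, whereas Theorem \ref{A} gives at most $q^{5n/4+1+\e}$. As an application, Corollary \ref{moments} gives the Lindel\"of bound on average for the fourth moment over $\F_0(q)$ and the eighth moment over $\F_2(q)$, for every $n$.

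Our starting point is Matringe's description (\cite{M}) of the essential vector by its restriction to the mirabolic subgroup. On that subgroup the essential Whittaker function is spherical, and is given by one formula whatever the conductor. Newforms of all conductors can therefore be inserted in a single Parseval identity. Folding this identity turns the problem into a large sieve for periodic functions on a lattice in $\R^n$. The lattice could be very skew, but cuspidality forces its successive minima to interlace with those of a lattice given by the level structure. This interlacing produces the exponents of $D_\kappa$.

\begin{rem*}
Bounding Fourier coefficients by folding a horosphere into a fundamental domain is an old idea, used for $G_n$ in \cite{V}. Our decay lemma is modelled on Harder's proof (\cite{Ha}) that cusp forms over function fields have compact support. The lower bounds come from root numbers, and extend the phenomenon of \cite{IL}.

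We do not prove that Theorem \ref{A} is sharp for $\D^L$ when $\nu>4$. In that range our extremal sequences use the other Fourier coefficients. We also do not study the dependence on $T$.
\end{rem*}

\section{Preliminaries}

We collect the facts that we need about essential vectors, $L$-functions of pairs, and lattices. We always use the dual definition of $\D(\F,X)$: it is the best constant in
$$\sum_{w(\m)\leq X}\Big|\sum_{\pi\in\F}c_\pi A_\pi(\m)\Big|^2\leq\D(\F,X)\sum_{\pi\in\F}|c_\pi|^2.$$

\subsection{Essential Whittaker functions}

Let $\eta=(0,\dots,0,1)$. We denote by $P_n$ the mirabolic subgroup, which is the stabiliser of $\eta$ in $G_n$. We denote by $N_n$ the upper triangular unipotent subgroup, and by $\delta$ the modulus character of the Borel subgroup. We set $K=G_n(\widehat\Z)$ and $K(q)=\{k\in K,\ \eta k\equiv\eta \bmod q\}$. Whittaker models are taken with respect to the standard character of $\A/\Q$.

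By \cite{JPS} (see also \cite{J} and \cite{M}), the finite part of a newform $\pi$ has a line of $K(q_\pi)$-fixed vectors, and no nonzero vector fixed by $K(q')$ for a proper divisor $q'$ of $q_\pi$. Let $W_\pi^{ess}$ be the Whittaker function on this line with value $1$ at the identity. The following formula is the main result of \cite{M} (see also \cite{Mi}), combined with Shintani's formula (\cite{S}).

\begin{prop}\label{ess}
Let $t=diag(t_1,\dots,t_{n-1},1)$ have positive rational entries, viewed as finite ideles. Then $W_\pi^{ess}(t)=\delta^{1/2}(t)A_\pi(\m)$ if $t_i=m_i\cdots m_{n-1}$ for some $\m$ with $m_n=1$, and $W_\pi^{ess}(t)=0$ otherwise.
\end{prop}

Let $\chi_\pi$ be the completely multiplicative function whose value at $p$ is the product of the entries of $\alpha_\pi(p)$. It is the Dirichlet character modulo $q_\pi$ attached to the central character, and $A_\pi(\m)=\chi_\pi(m_n)A_\pi(m_1,\dots,m_{n-1},1)$.

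Let $G^1=\{g\in G_n(\R),\ |\det g|=1\}$. We denote by $W_\mu$ the completed spherical Whittaker function on $G^1$. It is continuous in $\mu$ and never identically zero. By Stade's formula (\cite{St}), the integral
\begin{equation}\label{stade}
\int_{N_n(\R)\backslash G^1}|W_\mu(g)|^2|\eta g|^{-ns}dg
\end{equation}
equals $\prod_{a,b}\Gamma_\R(s+\mu_a+\overline{\mu_b})$, up to a factor depending only on $n$ and $s$. We denote by $\phi_\pi$ the cusp form in $\pi$ with Whittaker function $W_{\mu_\pi}\otimes W_\pi^{ess}$.

Finally, the limit multiplicity theorem (\cite{FL}, see also \cite{BM}) gives, for large primes $q$,
\begin{equation}\label{count}
|\F_0(q)|\gg q^{n-1},\qquad |\F_1(q)|\gg q^n\qquad(n\geq2).
\end{equation}
For $n=1$, newforms are even primitive Dirichlet characters. The second bound in (\ref{count}) is then clear, and Theorem \ref{A} for $\kappa=1,2$ is the classical large sieve. We use (\ref{count}) only for Theorem \ref{B}.

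\subsection{$L$-functions of pairs}\label{pairs}

Our $L$-functions are products over the finite primes. Set $\vartheta=\frac12-\frac1{n^2+1}$. By \cite{LRS} and \cite{MS}, the entries of $\mu_\pi$ have real part in $[-\vartheta,\vartheta]$. Moreover, at every prime $p$, the inverse roots of the Euler factors of $L(s,\pi)$ and $L(s,\pi\times\pi^\vee)$ are bounded by $p^\vartheta$ and $p^{2\vartheta}$ respectively.

The only pole of $L(s,\pi\times\pi^\vee)$ is a simple pole at $s=1$, with residue $\rho_\pi>0$. Its conductor is at most $q_\pi^{2n}$ by \cite{BH}. By \cite{Li},
\begin{equation}\label{li}
\rho_\pi\ll q_\pi^\e,\qquad L(1+\e,\pi\times\pi^\vee)\ll q_\pi^\e.
\end{equation}

Let $\sigma$ be a newform on $G_j$ with $j\leq n$, and suppose that $q_\pi$ and $q_\sigma$ are coprime and not both $1$. At each prime one of the two representations is unramified. Hence Cauchy's identity gives
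\begin{equation}\label{cauchy}
L(s,\pi\times\sigma)=\sum_{\m}A_\pi(\m)A_\sigma(\m)w(\m)^{-s},
\end{equation}
where $\m$ runs through $j$-tuples, completed by $1$'s in $A_\pi(\m)$. This function is entire and satisfies the usual functional equation (\cite{JPS2}, \cite{Co}). Its gamma factor is $\prod_{a,b}\Gamma_\R(s+\mu_{\pi,a}+\mu_{\sigma,b})$, its conductor is $q_\pi^jq_\sigma^n$, and its root number is
\begin{equation}\label{root}
\varepsilon(\pi\times\sigma)=\varepsilon(\pi)^j\varepsilon(\sigma)^n\chi_\pi(q_\sigma)\chi_\sigma(q_\pi).
\end{equation}

\subsection{Lattices}

We denote by $\ell_1(L)\leq\dots\leq\ell_n(L)$ the successive minima of a lattice $L\subset\R^n$, and by $L^*$ its dual. We use the following standard facts (see \cite{Ca}).
\begin{itemize}
\item One has $\ell_1(L)\cdots\ell_n(L)\asymp\covol(L)$ and $\ell_i(L)\ell_{n+1-i}(L^*)\asymp1$.
\item A sublattice of rank $i$ has covolume $\gg\ell_1(L)\cdots\ell_i(L)$.
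\item If $\covol(L)=1$, a primitive sublattice of $L$ and its annihilator in $L^*$ have the same covolume.
\item If $\mathcal C$ is a symmetric convex body and $L\cap\mathcal C$ spans the subspace $V$, then
\begin{equation}\label{blich}
|L\cap\mathcal C|\ll \mathrm{vol}(\mathcal C\cap V)/\covol(L\cap V).
\end{equation}
\end{itemize}

For two lattices $L'\subset L$, we measure the failure of interlacing by
$$h(L,L')=\max\Big(1,\ \max_{1\leq i<n}\frac{\ell_{i+1}(L)}{\ell_i(L')}\Big).$$

\begin{LM}\label{interlace}
Let $L'$ have index $q$ in $L$, let $h=h(L,L')$, and let $M$ be $L$ or $L'$. Then $\ell_n(M)/\ell_1(M)\ll qh^{n-1}$. Every sublattice of $M$ of rank $i$ has covolume
$$\gg h^{-n^2}q^{-i(n-i)/n}\covol(M)^{i/n}.$$
\end{LM}
\begin{proof}
We have $\prod_i\ell_i(L')\asymp q\prod_i\ell_i(L)$, and $\ell_i(L')\geq\ell_{i+1}(L)/h$ for $i<n$. Hence $\ell_n(L')\ll qh^{n-1}\ell_1(L)$. As $\ell_i(L)\leq\ell_i(L')$, the first assertion follows. The second one follows from the inequality
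$$(\ell_1\cdots\ell_i)^n\geq(\ell_1\cdots\ell_n)^i(\ell_1/\ell_n)^{i(n-i)}$$
for the minima of $M$.
\end{proof}

\section{Mirabolic restriction and the support of newforms}

We first express mean squares of Fourier coefficients as sums over lattice points. We then show that only interlacing lattices matter.

\subsection{Mirabolic restriction for sums of newforms}

Set $\LL=G_n(\Z)\backslash G^1$. We identify $G_n(\Q)\R_{>0}\backslash G_n(\A)$ with $G_n(\Z)\backslash(G^1\times K)$, and give $K$ volume $1$. This defines the norm $\|\phi\|$ of a cusp form. The $\phi_\pi$ are pairwise orthogonal.

For $(g,k)\in G^1\times K$, the value $\phi_\pi(g,k)$ depends on $k$ only through the primitive row vector $v=\eta k^{-1}$ modulo $q_\pi$. We denote it by $\phi_\pi(g;v)$, and we set $\phi_\pi(g;v)=0$ if $v\in\Z^n$ is not primitive modulo $q_\pi$. For $\gamma\in G_n(\Z)$ and $m\geq1$, we have
\begin{equation}\label{equiv}
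\phi_\pi(\gamma g;v)=\phi_\pi(g;v\gamma),\qquad \phi_\pi(g;mv)=\chi_\pi(m)\phi_\pi(g;v).
\end{equation}
We extend the notation $\phi(g;v)$ by linearity to finite sums $\phi=\sum c_\pi\phi_\pi$, in which the conductors may differ.

\begin{prop}\label{parseval}
There is a constant $\gamma_n>0$ such that, for every such sum and every $B>0$,
$$\int_\LL\sum_{\substack{v\in\Z^n\ \mathrm{primitive}\\|vg|\leq B}}|\phi(g;v)|^2dg=\gamma_n\sum_{\m,\ m_n=1}\ \int\limits_{w(\m)|\eta g|^n\leq B^n}\Big|\sum_\pi c_\pi A_\pi(\m)W_{\mu_\pi}(g)\Big|^2dg,$$
where the last integral is taken in $N_n(\R)\backslash G^1$.
\end{prop}
\begin{proof}
Let $r$ be a common multiple of the conductors. For $g=(g_\infty,g_f)\in G_n(\A)$, set $F(g)=[K:K(r)]$ if $\eta g_f\in\eta K(r)$ and $|\eta g_\infty|^n\leq B^n|\det g|_\A$. Set $F(g)=0$ otherwise. The function $F$ is left invariant under $P_n(\Q)$, $N_n(\A)$ and $\R_{>0}$. We compute
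$$I=\int_{P_n(\Q)\R_{>0}\backslash G_n(\A)}|\phi(g)|^2F(g)dg$$
in two ways.

We first sum over $P_n(\Q)\backslash G_n(\Q)=\Q^n-\{0\}$. At $(g,k)\in G^1\times K$, a vector $v$ contributes if and only if it is primitive in $\Z^n$, $|vg|\leq B$, and $\eta k^{-1}\equiv v\bmod r$. The last condition defines a coset of $K(r)$ in $K$. So $I$ is the left hand side.

Next, we apply Parseval's formula successively along the columns of $N_n$, starting from the last one. The constant terms vanish because $\phi$ is cuspidal, and at each step the nontrivial characters form a single rational orbit. This is the unfolding of \cite{JS}. It gives, up to a constant depending only on the measures,
$$I=\int_{N_n(\A)\R_{>0}\backslash G_n(\A)}\Big|\sum_\pi c_\pi W_{\mu_\pi}(g_\infty)W^{ess}_\pi(g_f)\Big|^2F(g)dg.$$
On the support of $F$, the Iwasawa decomposition reads $g_f=utk$, with $t$ as in Proposition \ref{ess} and $k\in K(r)$, and the measure is $\delta^{-1}(t)dk$. The integration over $k$ cancels the factor $[K:K(r)]$. We conclude by Proposition \ref{ess}, since $|\det t|_\A=w(\m)^{-1}$.
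\end{proof}

\begin{cor}\label{norm}
One has $\|\phi_\pi\|^2\ll q_\pi^\e\rho_\pi\ll q_\pi^{2\e}$.
\end{cor}
\begin{proof}
Take $\phi=\phi_\pi$, and integrate the identity against $B^{-ns}dB/B$ for $s>1$. We find that
$$\int_\LL\sum_{v\ \mathrm{primitive}}|\phi_\pi(g;v)|^2|vg|^{-ns}dg$$
is $\gamma_n$ times the product of (\ref{stade}) and of $\sum_{m_n=1}|A_\pi(\m)|^2w(\m)^{-s}$. For $s\leq2$, the bounds of Section \ref{pairs} show that the first factor is bounded. With Cauchy's identity, they also show that the second is $\ll q_\pi^\e L(s,\pi\times\pi^\vee)$.

Now multiply by $s-1$ and let $s$ tend to $1$. Primitive vectors are equidistributed among the primitive classes modulo $q_\pi$. So Fatou's lemma gives $\|\phi_\pi\|^2\ll q_\pi^\e\rho_\pi$, and we conclude by (\ref{li}).
\end{proof}

\begin{cor}\label{transfer}
There is $C=C(n,T)\geq1$ with the following property. Let $\F$ be a finite family of newforms, and let $B=CX^{1/n}$. Suppose that
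\begin{equation}\label{geom}
\int_\LL\sum_{0<|vg|\leq B}|\phi(g;v)|^2dg\leq D\|\phi\|^2
\end{equation}
for every linear combination $\phi$ of the $\phi_\pi$ with $\pi\in\F$. Then
\begin{equation}\label{weighted}
\sum_{w(\m)\leq X}\Big|\sum_{\pi\in\F}c_\pi A_\pi(\m)\Big|^2\ll D\sum_{\pi\in\F}|c_\pi|^2\|\phi_\pi\|^2.
\end{equation}
If (\ref{geom}) holds with $v$ restricted to primitive vectors, then (\ref{weighted}) holds with $\m$ restricted by $m_n=1$.
\end{cor}
\begin{proof}
By compactness, there are finitely many functions $f$, each a cut-off of some $W_\mu$ with compact support modulo $N_n(\R)$, such that every $\mu$ of norm at most $T$ satisfies $|\langle W_\mu,f\rangle|\geq1$ for one of them. We choose $C$ so that $|\eta g|\leq C$ on their supports. Splitting $\F$, we may assume that a single $f$ works for all $\pi$.

For $m\geq1$, apply Proposition \ref{parseval} with radius $B/m$ and coefficients $c_\pi\chi_\pi(m)/\langle W_{\mu_\pi},f\rangle$. When $w(\m)\leq X/m^n$, the domain of integration on the right contains the support of $f$. By the Cauchy--Schwarz inequality, the right hand side thus dominates the part $m_n=m$ of the sum in (\ref{weighted}). By (\ref{equiv}), the left hand side is the part of (\ref{geom}) where $v$ is $m$ times a primitive vector, for $\phi=\sum c_\pi\phi_\pi/\langle W_{\mu_\pi},f\rangle$. We sum over $m$, or take $m=1$ for the last assertion.
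\end{proof}

Write $\mathbf e(x)=e^{2\pi ix}$. Let $\phi$ be a combination of newforms of conductor exactly $q$. We expand it as
$$\phi(g;v)=\sum_{\alpha\in q^{-1}\Z^n/\Z^n}\widehat\phi(g;\alpha)\mathbf e(v\alpha),$$
where the $\alpha$ are column vectors. By (\ref{equiv}), we have $\widehat\phi(\gamma g;\alpha)=\widehat\phi(g;\gamma^{-1}\alpha)$.

\begin{LM}\label{new}
The coefficient $\widehat\phi(g;\alpha)$ vanishes unless $\alpha$ has order exactly $q$.
\end{LM}
\begin{proof}
Let $p$ divide $q$. The sum of $\phi(g;v)$ over a fibre of $(\Z/q)^n\to(\Z/(q/p))^n$ is a multiple of a value of the right average of $\phi$ under $K(q/p)$. This average is zero.
\end{proof}

\subsection{Decay away from interlacing lattices}

We fix a large compact neighbourhood $\Omega$ of $1$ in $G^1$, and a basis of the Lie algebra. For a smooth function $f$ on $G^1$ and an integer $A\geq0$, we set
$$S_Af(g)=\sum_Y\int_\Omega|Yf(gy)|^2dy,$$
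where $Y$ runs through the monomials of degree at most $A+n^2$ in this basis, acting on the right.

\begin{LM}\label{decay}
Let $\Lambda'\subset\Lambda$ be lattices in $\Q^n$. Let $f$ be a cusp form on $G^1$ for some congruence subgroup. Suppose that $f$ is left invariant under $1+U$ whenever $U^2=0$ and $\Lambda U\subset\Lambda'$. Then
$$|f(g)|^2\ll_{n,A}h(\Lambda g,\Lambda'g)^{-2A}S_Af(g).$$
\end{LM}
\begin{proof}
Write $L=\Lambda g$, $L'=\Lambda'g$ and $h=h(L,L')$. For bounded $h$, this is Sobolev's inequality. So we assume that $h=\ell_{i+1}(L)/\ell_i(L')$ is large in terms of $n$.

Choose independent vectors $y_1,\dots,y_i$ of $L'$ of length at most $\ell_i(L')$, and let $E$ be their real span. Choose independent linear forms $x_1,\dots,x_{n-i}$ in $L^*$ of norm $\ll1/\ell_{i+1}(L)$. The integers $x_a(y_b)$ are $\ll1/h$, so they are zero. Hence the maps $z\mapsto x_a(z)y_b$ form a basis of $\mathfrak n=Hom(\R^n/E,E)$, and they have norm $\ll1/h$.

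These maps send $L$ into $L'$. They are therefore periods of the function $F(U)=f(g(1+U))$ on $\mathfrak n$. The group $g(1+\mathfrak n)g^{-1}$ is the unipotent radical of a proper rational parabolic subgroup, so $F$ has mean zero.

Thus $F$ and all its derivatives are functions of mean zero on a torus of diameter $\ll1/h$. Applying the mean value inequality $A$ times, we get $|F(0)|\ll h^{-A}\sup|\nabla^AF|$. The supremum may be taken over a fixed neighbourhood of $0$, and Sobolev's inequality gives the result.
\end{proof}

Let $\phi$ be a combination of newforms of conductor $q$. For $v\in\Z^n$ primitive modulo $q$, and for $\alpha$ of order $q$ modulo $\Z^n$, we set
$$L^v=(\Z v+q\Z^n)g,\qquad L_\alpha=\{ug,\ u\in\Z^n,\ u\alpha\in\Z\},$$
$$h(g;v)=h(L^v,q\Z^ng),\qquad h(g;\alpha)=h(\Z^ng,L_\alpha).$$
In both pairs the index is $q$.

\begin{prop}\label{support}
For every integer $A\geq0$, the two integrals
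$$\int_\LL q^{-n}\sum_{v\bmod q}h(g;v)^{2A}|\phi(g;v)|^2dg,\qquad \int_\LL\sum_\alpha h(g;\alpha)^{2A}|\widehat\phi(g;\alpha)|^2dg$$
are $\ll_A\|\phi\|^2$, uniformly in $q$.
\end{prop}
\begin{proof}
By (\ref{equiv}), Lemma \ref{decay} applies to $\phi(\cdot\,;v)$ and to $\widehat\phi(\cdot\,;\alpha)$ with the above pairs of lattices. We sum over $v$ or $\alpha$, using the finite Parseval formula in the second case, and we integrate over $\LL$. As the measure on $\LL$ is right invariant, both integrals are $\ll\sum_Y\|Y\phi\|^2$. This is $\ll_A\|\phi\|^2$ by elliptic regularity, because $\phi$ is an orthogonal sum of $O(n)$-fixed vectors with bounded Casimir eigenvalues.
\end{proof}

\section{Upper bounds}

We now verify (\ref{geom}) for each of our families. We set $B=CX^{1/n}$ and $H=(qX)^\e$, and we write $L=\Z^ng$.

We call $v$, or $\alpha$, \emph{good} for $g$ if $h(g;v)\leq H$, respectively $h(g;\alpha)\leq H$. Otherwise we call it \emph{bad}. If $h$ is either of these two quantities, for a conductor at most $q$, then Lemma \ref{interlace} gives $1/\ell_1(L)\ll qh^{n-1}$. Hence
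\begin{equation}\label{trivial}
|\{u\in\Z^n,\ |ug|\leq B\}|\ll(Bq)^nh^{n^2}.
\end{equation}

\subsection{Fixed conductor}

\begin{prop}\label{fixed}
For $\kappa=0,1$, the family $\F_\kappa(q)$ satisfies (\ref{geom}) with $D\ll H^{O(1)}D_\kappa(q,X)$. For the sum over primitive vectors, $D_\kappa$ can be replaced by $D_\kappa^\circ$.
\end{prop}
\begin{proof}
By (\ref{trivial}) and Proposition \ref{support}, the bad classes modulo $q$ contribute $\ll q^n(Bq)^nH^{n^2-2A}\|\phi\|^2$. This is $\ll\|\phi\|^2$ for $A$ large.

Let $\kappa=1$ and let $v$ be good. The number of $u\equiv v\bmod q$ with $|ug|\leq B$ is at most the number of points of $qL$ of length at most $2B$. If these points span a space of dimension $i$, then by (\ref{blich}) and Lemma \ref{interlace} their number is
$$\ll H^{n^2}B^iq^{-i+i(n-i)/n}=H^{n^2}B^iq^{-i^2/n}.$$
Moreover $\int_\LL\sum_{v\bmod q}|\phi(g;v)|^2dg\leq q^n\|\phi\|^2$, and the result follows.

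Let $\kappa=0$. Then $\phi(g;v)$ and $L^v$ depend only on the orbit of $v$ under $(\Z/q)^\times$. The vectors $ug$, for $u$ in this orbit, lie in the lattice $L^v$, which has covolume $q^{n-1}$. Suppose that $v$ is good, and that the points of $L^v$ of length at most $B$ span a space of dimension $i$. Their number is then
$$\ll H^{n^2}B^iq^{-i(n-1)/n+i(n-i)/n}=H^{n^2}B^iq^{-i(i-1)/n}.$$
If $i=1$, at most two of them are primitive in $L$. Finally, the sum of $|\phi(g;v)|^2$ over the orbits has integral at most $q^n\varphi(q)^{-1}\|\phi\|^2$, where $\varphi$ is Euler's function.
\end{proof}

\subsection{Varying conductor}

When the conductor varies we work with the frequencies $\alpha$. A point of $\Q^n$ is called good if it is good for the conductor equal to its order modulo $\Z^n$. The next lemma limits the clustering of such points.

\begin{LM}\label{farey}
Let $g\in G^1$ and $\alpha_0\in\R^n$. Let $Z$ be the number of good $\alpha\in\Q^n$, of order at most $q$, such that $|g^{-1}(\alpha-\alpha_0)|\leq1/B$. Then $B^nZ\ll H^{n^2}D_2(q,X)$.
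\end{LM}
\begin{proof}
We may assume that $Z\geq2$. To a point $\alpha$ of order $r$ we attach the vector $(r,r\alpha)\in\Z^{n+1}$. These vectors are distinct, and lie in the symmetric convex body
$$\mathcal C=\{(t,u),\ |t|\leq q,\ |g^{-1}(u-t\alpha_0)|\leq q/B\}.$$
Let $V$ be their span. It has dimension $k+1$ with $k\geq1$. Let $V_0$ be its intersection with the hyperplane $t=0$. We equip $V_0$ with the norm $|g^{-1}u|$, and $V$ with the product of the corresponding measure by $dt$.

Choose $(d,u_0)\in V\cap\Z^{n+1}$ with $d>0$ minimal. By (\ref{blich}),
$$Z\ll\frac{q(q/B)^k}{d\cdot\covol(V_0\cap\Z^n)}.$$
Let $M$ be the lattice of the $vg$ such that $v\in\Z^n$ annihilates $V_0$. It has rank $i=n-k$, and the same covolume as $V_0\cap\Z^n$.

Take one of our points $\alpha$, of order $r$. As $\alpha-u_0/d$ lies in $V_0$, we have $v\alpha\in d^{-1}\Z$ whenever $vg\in M$. So $M\cap L_\alpha$ has index at most $d$ in $M$. We apply Lemma \ref{interlace} to the lattice $L_\alpha$, of covolume $r$, and obtain
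$$d\cdot\covol(M)\geq\covol(M\cap L_\alpha)\gg H^{-n^2}r^{-i(k-1)/n}\geq H^{-n^2}q^{-i(k-1)/n}.$$
Hence
$$B^nZ\ll H^{n^2}B^iq^{k+1+i(k-1)/n}=H^{n^2}B^iq^{n+1-i(i+1)/n}.$$
Up to the factor $H^{n^2}$ and a constant, this is the $i$-th term of $D_2(q,X)$.
\end{proof}

\begin{prop}\label{varying}
The family $\F_2(q)$ satisfies (\ref{geom}) with $D\ll H^{n^2}D_2(q,X)$.
\end{prop}
\begin{proof}
Write $\phi=\sum_{r\leq q}\phi_r$ according to the conductor. By Lemma \ref{new}, we have $\phi(g;v)=\sum_\alpha b_\alpha\mathbf e(v\alpha)$, where $b_\alpha=\widehat{\phi_r}(g;\alpha)$ for $\alpha$ of order $r$. Moreover $\int_\LL\sum|b_\alpha|^2dg\leq\|\phi\|^2$.

There are at most $q^{n+1}$ frequencies. By the Cauchy--Schwarz inequality, (\ref{trivial}) and Proposition \ref{support}, the bad ones contribute $\ll q^{n+1}(Bq)^nH^{n^2-2A}\|\phi\|^2$, which is negligible.

For the good ones we use the classical large sieve argument. Let $F\geq0$ be a Schwartz function on $\R^n$ which is at least $1$ on the unit ball, and whose Fourier transform is supported in the unit ball. Poisson's formula gives
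$$\sum_vF(vg/B)\Big|\sum_{\alpha\ \mathrm{good}}b_\alpha\mathbf e(v\alpha)\Big|^2=B^n\sum_{\alpha,\alpha'\ \mathrm{good}}b_\alpha\overline{b_{\alpha'}}\sum_{u\in\Z^n}\widehat F\big(Bg^{-1}(u+\alpha'-\alpha)\big).$$
By the inequality $2|b_\alpha b_{\alpha'}|\leq|b_\alpha|^2+|b_{\alpha'}|^2$ and Lemma \ref{farey}, this is $\ll H^{n^2}D_2(q,X)\sum|b_\alpha|^2$. We integrate over $\LL$.
\end{proof}

Theorem \ref{A} follows from Propositions \ref{fixed} and \ref{varying}, together with Corollaries \ref{transfer} and \ref{norm}.

\subsection{Classical newforms with trivial character}

We use Young's theorem (\cite{Y}) in its dual form. For $R,Y\geq1$,
\begin{equation}\label{young}
\sum_{\substack{a,b\geq1,\ ab\leq Y\\(a,b)=1}}\Big|\sum_{f\leq R}\ \sum_{\substack{\chi\bmod f\\ \mathrm{primitive}}}c_\chi\chi(a)\overline\chi(b)\Big|^2\ll(RY)^\e(R^2+Y)\sum_\chi|c_\chi|^2.
\end{equation}
Young's main theorem also has an average over twists by $(a/b)^{it}$. An average over a bounded interval is removed by Sobolev's inequality, at the cost of a logarithm.

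\begin{proof}[Proof of Theorem \ref{C}]
Proposition \ref{parseval}, its corollaries and Lemma \ref{new} remain true for holomorphic newforms of fixed weight. One replaces $W_\mu$ by the Whittaker function of a lowest weight vector, and the proofs are the same. So it is enough to prove, for each $g$, that
\begin{equation}\label{goalC}
\sum_{\substack{v\ \mathrm{primitive}\\|vg|\leq B}}\Big|\sum_{r\leq q}\Phi_r(v)\Big|^2\ll(qX)^\e(q^2+X)\sum_{r\leq q}\|\Phi_r\|^2.
\end{equation}
Here $\Phi_r=\phi_r(g;\cdot)$ is a function on $\mathbb P^1(\Z/r)$, and its norm is taken for the probability measure. For each prime $p|r$, it has sum zero on the fibres over $\mathbb P^1(\Z/(r/p))$.

We write $v=(a,b)$ in a reduced basis of $L$, so that $|ab|\ll X$. The four vectors with $ab=0$ contribute $\ll q^{2+\e}\sum\|\Phi_r\|^2$, by the Cauchy--Schwarz inequality. Changing signs, we may then assume that $a,b>0$.

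We stratify $\mathbb P^1(\Z/r)$ by $d_1=(a,r)$ and $d_2=(b,r)$, and put $d=d_1d_2$. The ratio $(a/d_1)/(b/d_2)$ identifies a stratum with $(\Z/(r/d))^\times$. Hence
$$\Phi_r(a,b)=\sum_{\substack{d_1|a,\ d_2|b\\ d|r}}\ \sum_{\chi\bmod r/d}c(d_1,d_2,\chi)\chi(a/d_1)\overline\chi(b/d_2).$$
Let $f$ be the conductor of $\chi$, and write $r=dft$. We claim that
\begin{equation}\label{claim}
\sum_{d_1,d_2,\chi}\frac td|c(d_1,d_2,\chi)|^2\ll r^\e\|\Phi_r\|^2.
\end{equation}

Suppose first that $r=p^k$. A stratum with $r/d\geq p^2$ is a union of fibres, so only primitive characters occur on it. On a stratum with $r/d=p$, the coefficient of the trivial character is $-1/(p-1)$ times the sum of the values of $\Phi_r$ at the remaining one or two points of the fibre containing it. With Parseval's formula, this gives
$$\sum_{d_1,d_2,\chi} t\varphi(r/d)|c(d_1,d_2,\chi)|^2\leq3\sum_{x\in\mathbb P^1(\Z/r)}|\Phi_r(x)|^2.$$
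For general $r$, the space of functions and both Hermitian forms are tensor products over the primes dividing $r$. The same inequality thus holds with one factor $3$ for each such prime, and (\ref{claim}) follows.

We insert the expansions in the left hand side of (\ref{goalC}). We apply the Cauchy--Schwarz inequality to the sums over $d_1|a$, $d_2|b$ and $t\leq q$, with weight $1/t$. This costs $(qX)^\e$ and introduces a factor $t$.

For fixed $(d_1,d_2,t)$, the primitive character inducing $\chi$ determines $r$. We replace $\chi$ by this character, drop the condition $(ab/d,t)=1$ by positivity, and apply (\ref{young}) to the pair $(a/d_1,b/d_2)$. As $(q/d)^2+X/d\leq(q^2+X)/d$, Inequality (\ref{claim}) gives (\ref{goalC}).
\end{proof}

\begin{cor}\label{moments}
For $n\geq2$ and $q\geq1$, one has
$$\sum_{\pi\in\F_0(q)}|L(1/2,\pi)|^4\ll q^{n-1+\e},\qquad\sum_{\pi\in\F_2(q)}|L(1/2,\pi)|^8\ll q^{n+1+\e}.$$
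\end{cor}
\begin{proof}
By Cauchy's identity, $L(s,\pi)^k=\sum b_k(\m)A_\pi(\m)w(\m)^{-s}$, where $b_k(\m)\ll w(\m)^\e$ does not depend on $\pi$. We apply the approximate functional equation (\cite[Theorem 5.3]{IK}) and separate the variables by Mellin inversion. We are left with the mean square of this series truncated at $X=q^{k/2+\e}$, for $Re(s)=1/2+\e$.

We take out the sum over $m_n$ by the triangle inequality, at the cost of $\sum_{m\leq X}m^{-n/2}\ll q^\e$. We then apply Theorem \ref{A} with $k=2$ and $k=4$, noting that $D_0^\circ(q,q)\ll q^{n-1}$ and $D_2(q,q^2)\ll q^{n+1}$.
\end{proof}

\section{Lower bounds}

We produce extremal sequences for a family on $G_n$ out of a second family on $G_j$. The point is that the root number (\ref{root}) can split as a product.

We fix a nonzero smooth function $u\geq0$ supported in $[1/2,1]$. For two sequences $b$ and $b'$ indexed by $j$-tuples, we set
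$$\langle b,b'\rangle_Y=\sum_\m b(\m)b'(\m)w(\m)^{-1/2}u(w(\m)/Y).$$

\begin{LM}\label{duality}
Let $\F$ and $\F'$ be finite families of newforms on $G_n$ and $G_j$, with $j\leq n$, whose conductors lie in $[q/2,q]$ and $[R/2,R]$ respectively, where $q>2$. Suppose that for $\pi\in\F$ and $\sigma\in\F'$ the conductors are coprime, and that $\chi_\pi(q_\sigma)\chi_\sigma(q_\pi)$ is the product of a function of $\pi$ and a function of $\sigma$. Then there are $Y\asymp q^jR^n$ and sums
$$b=\sum_{\pi\in\F}c_\pi A_\pi,\qquad b'=\sum_{\sigma\in\F'}c'_\sigma A_\sigma,\qquad|c_\pi|,|c'_\sigma|\leq1,$$
such that $|\langle b,b'\rangle_Y|\gg|\F||\F'|$.
\end{LM}
\begin{proof}
Let $\lambda(m)$ be the coefficients of (\ref{cauchy}). They satisfy $|\lambda(m)|\leq m^c$ for some $c=c(n)>0$. Write $\mu=(\mu_\pi,\mu_\sigma)$, let $\gamma_\mu$ be the gamma factor, and let $\widehat u$ be the Mellin transform of $u$. The functional equation gives
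$$\langle A_\pi,A_\sigma\rangle_Y=\varepsilon(\pi\times\sigma)\sum_{m\geq1}\frac{\overline{\lambda(m)}}{\sqrt m}\,u_\mu(mx),\qquad x=\frac Y{q_\pi^jq_\sigma^n},$$
where
$$u_\mu(x)=\frac1{2\pi i}\int_{Re(s)=1}\widehat u(-s)\frac{\gamma_{-\mu}(1/2+s)}{\gamma_\mu(1/2-s)}x^{-s}ds.$$
The parameter $\mu$ varies in a fixed compact set. The function $u_\mu(x)$ is continuous in $(\mu,x)$ and, for each $\mu$, is not identically zero. It is $\ll_Ax^{-A}$ for every $A\geq1$, uniformly in $\mu$.

For a given $\mu_0$, let $x_0$ be a point where $x^{c+4}|u_{\mu_0}(x)|$ is maximal. Then
$$\sum_{m\geq2}m^c|u_{\mu_0}(mx_0)|\leq(\zeta(4)-1)|u_{\mu_0}(x_0)|<\tfrac1{10}|u_{\mu_0}(x_0)|.$$
So for $(\mu,x)$ in a neighbourhood of $(\mu_0,x_0)$, the sum over $m$ equals $u_{\mu_0}(x_0)(1+z)$ with $|z|\leq1/2$. By compactness, finitely many $\mu_0$ suffice.

By the pigeonhole principle, we can pass to subfamilies containing a fixed positive proportion of $\F$ and $\F'$, on which the archimedean parameters and the logarithms of the conductors are almost constant. For a suitable $Y\asymp q^jR^n$, all the pairs $(\mu,x)$ then lie in one of the above neighbourhoods. By (\ref{root}) and our assumption, we can choose $c_\pi$ and $c'_\sigma$ of modulus $1$ on these subfamilies so that $c_\pi c'_\sigma\varepsilon(\pi\times\sigma)=1$. We take the other coefficients to be zero.
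\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Put $X=q^\nu$. By Theorem \ref{A}, only lower bounds are needed. The ratio of the terms $i+1$ and $i$ of $D_\kappa$ is $(X/q^{2i+\kappa})^{1/n}$. So for $1\leq i\leq n-1$, the term $i$ is the largest one when $2i-2+\kappa\leq\nu\leq2i+\kappa$. The term $X$ is the largest one when $\nu\geq2n-2+\kappa$.

\medskip\noindent\emph{The first terms.} A sequence supported on $\m=(1,\dots,1)$ gives $\D^L\geq|\F_\kappa(q)|$. By (\ref{count}), this accounts for the term $i=0$. For $\kappa=0$, we have $A_\pi(1,\dots,1,m)=1$ when $q\nmid m$. This gives $\D\gg q^{n-1}X^{1/n}$, which is the term $i=1$.

\medskip\noindent\emph{The intermediate terms.} Let $1\leq i\leq n-1$, and suppose that $j=i-1+\kappa$ is at least $1$. The constants $\D$ and $\D^L$ increase with $X$, and the exponents are continuous in $\nu$. It is therefore enough to treat $j<\nu<2i+\kappa=i+j+1$.

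Let $R$ be a small constant multiple of $(X/q^j)^{1/n}$. Then $R\to\infty$ and $R=o(q)$, so that $X\geq R^{n+j}$. Fix a prime $r\in[R/2,R]$. We choose $\F\subset\F_\kappa(q)$ on $G_n$, and $\F'$ on $G_j$, as follows.
\begin{itemize}
\item If $\kappa=0$, then $\F=\F_0(q)$, and $\F'$ is the union of the $\F_1(p)$ over the primes $p\in[R/2,R]$.
\item If $\kappa=1$, then $\F=\F_1(q)$ and $\F'=\F_1(r)$.
\item If $\kappa=2$, then $\F$ is the union of the $\F_1(p)$ over the primes $p\in[q/2,q]$, and $\F'=\F_0(r)$.
\end{itemize}
In each case Lemma \ref{duality} applies, with $Y\leq X$ and $Y\asymp X$. By (\ref{count}), we have $|\F|\gg q^{n-1+\kappa-\e}$ and $|\F'|\gg R^{i-\e}$.

We apply Theorem \ref{A} on $G_j$, with $2-\kappa$ in place of $\kappa$. As $X\geq R^{2j}$, the last term is the largest, and $\D(\F',X)\ll q^\e X$. Taking $\ell^2$-norms over $w(\m)\leq X$, we get $\|b'\|^2\ll q^\e X|\F'|$. On the other hand, the lemma gives $\|b\|\|b'\|\gg X^{1/2}|\F||\F'|$. Hence
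$$\D(\F,X)\geq\|b\|^2/|\F|\gg q^{-\e}|\F||\F'|\gg q^{n-1+\kappa-3\e}R^i,$$
which is the term $i$.

\medskip\noindent\emph{The last term.} Let $\nu\geq2n-2$, so that $\nu>n$. It is enough to find one $\pi\in\F_0(q)$ with $\sum_{w(\m)\leq X}|A_\pi(\m)|^2\gg q^{-\e}X$.

Apply (\ref{weighted}) to $\F_0(q)$, with length $1$ and all $c_\pi=1$. We get
$$|\F_0(q)|^2\ll q^{n-1+\e}\sum_\pi\|\phi_\pi\|^2.$$
By (\ref{count}) and Corollary \ref{norm}, some $\pi$ satisfies $\rho_\pi\gg q^{-2\e}$. Let $\lambda(m)$ be the coefficients of $L(s,\pi\times\pi^\vee)$. We shift the contour to $Re(s)=-\e$, and use the functional equation and (\ref{li}). This gives
$$\sum_m\lambda(m)u(m/X)=\widehat u(1)\rho_\pi X+O(q^{n+O(\e)}).$$
For $q\nmid m$, we have $\lambda(m)=\sum_{w(\m)=m}|A_\pi(\m)|^2$. Moreover $|\lambda(q^k)|\leq(k+1)^{n^2}q^{2\vartheta k}$. By (\ref{li}), the multiples of $q$ thus contribute $\ll Xq^{2\vartheta-1+O(\e)}$. Both errors are smaller than the main term by a power of $q$. This proves the first assertion of the theorem.

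\medskip\noindent\emph{The coefficients of $L(s,\pi)$.} For $\nu\leq4$, a largest term of $D_\kappa^\circ$ is either the term $i=0$, or an intermediate term with $i\leq2$ and $j\in\{1,2\}$. If $j=1$, only the $\m=(m,1,\dots,1)$ occur in the above argument, and we are done.

Suppose that $j=2$, so that $D_\kappa(q,X)\ll q^\e|\F||\F'|$. Let $M=q^\beta$ with $\beta>0$ small. We have $R^i\leq X^{2/5}$, as $X\geq R^5$. Theorem \ref{A} on $G_2$ gives $\D^L(\F',Z)\ll q^\e(R^iZ^{1/2}+Z)$ for $1\leq Z\leq X$. Since $A_\sigma(m_1,m_2)=\chi_\sigma(m_2)\lambda_\sigma(m_1)$, we obtain
$$\sum_{m_2>M}\ \sum_{m_1\leq X/m_2^2}|b'(m_1,m_2)|^2\ll q^{2\e}|\F'|\big(X^{9/10}+X/M\big).$$
Theorem \ref{A} also gives $\|b\|^2\ll q^{2\e}|\F|^2|\F'|$. So for $\e$ small in terms of $\beta$, the terms with $m_2>M$ are negligible in $\langle b,b'\rangle_Y$. Therefore
$$\sum_{m_2\leq M}\ \sum_{m_1\leq X/m_2^2}|b(m_1,m_2)|^2\gg q^{-\e}|\F|^2|\F'|.$$
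Now the Jacobi--Trudi identity reads, with $\mu$ the M\"obius function,
$$A_\pi(m_1,m_2,1,\dots,1)=\sum_{d|m_2}\mu(d)\lambda_\pi(m_2/d)\lambda_\pi(m_1m_2d).$$
Here $m_1m_2d\leq X$ and $\lambda_\pi(m_2/d)\ll M$. The preceding double sum is thus $\ll M^{O(1)}\D^L(\F,X)|\F|$. We conclude by letting $\beta$ tend to $0$.
\end{proof}

\begin{thebibliography}{JPS2}
\bibitem[Bl]{Bl} V. Blomer, \emph{Density theorems for $GL(n)$}, Invent. Math. 232 (2023).
\bibitem[BM]{BM} F. Brumley and D. Mili\'cevi\'c, \emph{Counting cusp forms by analytic conductor}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).
\bibitem[BH]{BH} C. J. Bushnell and G. Henniart, \emph{An upper bound on conductors for pairs}, J. Number Theory 65 (1997).
\bibitem[Ca]{Ca} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.
\bibitem[Co]{Co} J. W. Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $GL_n$}, Fields Inst. Monogr. 20, 2004.
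\bibitem[DI]{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982).
\bibitem[DK]{DK} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).
\bibitem[FL]{FL} T. Finis and E. Lapid, \emph{An approximation principle for congruence subgroups II: application to the limit multiplicity problem}, Math. Z. 289 (2018).
\bibitem[Ha]{Ha} G. Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. 100 (1974).
\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, AMS Colloq. Publ. 53, 2004.
\bibitem[IL]{IL} H. Iwaniec and Xiaoqing Li, \emph{The orthogonality of Hecke eigenvalues}, Compos. Math. 143 (2007).
\bibitem[J]{J} H. Jacquet, \emph{A correction to Conducteur des repr\'esentations du groupe lin\'eaire}, Pacific J. Math. 260 (2012).
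\bibitem[JPS]{JPS} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981).
\bibitem[JPS2]{JPS2} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).
\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem[Li]{Li} Xiannan Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).
\bibitem[LRS]{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $GL(n)$}, Proc. Sympos. Pure Math. 66, 1999.
\bibitem[M]{M} N. Matringe, \emph{Essential Whittaker functions for $GL(n)$}, Doc. Math. 18 (2013).
\bibitem[Mi]{Mi} M. Miyauchi, \emph{Whittaker functions associated to newforms for $GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan 66 (2014).
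\bibitem[MS]{MS} W. M\"uller and B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $GL_n$}, Geom. Funct. Anal. 14 (2004).
\bibitem[PT]{PT} A. Pascadi and J. Thorner, \emph{Large sieves for $GL_n$ and applications}, preprint, 2025.
\bibitem[S]{S} T. Shintani, \emph{On an explicit formula for class-1 ``Whittaker functions'' on $GL_n$ over $P$-adic fields}, Proc. Japan Acad. 52 (1976).
\bibitem[St]{St} E. Stade, \emph{Archimedean $L$-factors on $GL(n)\times GL(n)$ and generalized Barnes integrals}, Israel J. Math. 127 (2002).
\bibitem[TZ]{TZ} J. Thorner and A. Zaman, \emph{An unconditional $GL_n$ large sieve}, Adv. Math. 378 (2021).
\bibitem[V]{V} A. Venkatesh, \emph{Large sieve inequalities for $GL(n)$-forms in the conductor aspect}, Adv. Math. 200 (2006).
\bibitem[Y]{Y} M. P. Young, \emph{The large sieve for self-dual Eisenstein series of varying levels}, arXiv:2208.03358.
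\end{thebibliography}

\end{document}
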